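\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{problem}{Problem}

\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[An equivalence relation not measure equivalent to any group]
{A measure preserving equivalence relation that is\\ not measure equivalent to any group}
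\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an ergodic probability measure preserving equivalence relation $\cR$ that is not measure equivalent to any countable group. In fact, $\cR$ does not measure embed into any locally compact second countable group. Thus the Feldman--Moore problem on free actions has a negative answer even if one is allowed to pass to a class-bijective extension, to restrict to a subset, and to enlarge the relation. The relation $\cR$ is generated by two free actions of $\SL_3(\mathbb Z)$ glued along a hyperfinite subrelation. We show that every cocycle on every extension of $\cR$, with values in any locally compact second countable group, is compact along both actions.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
Orbit equivalence relations link ergodic theory to group theory and to von Neumann algebras. A probability measure preserving (pmp) action of a countable group $\Lambda$ determines the equivalence relation whose classes are its orbits. Feldman and Moore \cite{FM77} proved that every countable pmp equivalence relation arises in this way. The action is usually far from free, and then $\Lambda$ says little about the relation. A free action is much more informative: it provides a cocycle that embeds each class into $\Lambda$, through which the geometry and the representation theory of $\Lambda$ can be applied. It is therefore a basic question how far free actions account for all pmp equivalence relations.

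Feldman and Moore asked whether every ergodic pmp equivalence relation is generated by a free action. The first counterexamples were found by Furman \cite{Fur99}. Popa and Vaes \cite{PV11} then showed that the failure can persist under all amplifications. This happens for the orbit relation of $\SL_n(\mathbb Z)\curvearrowright\mathbb R^n$, $n\geq5$, restricted to a set of finite measure. In the Borel setting, Thomas \cite{Tho09} proved that the universal countable Borel equivalence relation is not reducible to a free action. There is a parallel development for II$_1$ factors. It starts with Connes' factors that do not come from groups \cite{Con75}, and leads to the recent construction by Fern\'andez Quero, Ioana and Tan \cite{FIT26} of factors that are not crossed products by any infinite group.

These results concern a given object and its amplifications. Measured group theory works with a looser notion of coming from a group. In the spirit of Gromov's measure equivalence \cite{Gro93}, one may first replace the relation by a class-bijective extension. The cocycle superrigidity theorems behind the results above do not survive this operation.

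\begin{definition}\label{def:me}
Let $\cR$ be an ergodic pmp equivalence relation.
\begin{enumerate}
\item $\cR$ is \emph{measure equivalent} to a countable group $\Lambda$ if some extension of $\cR$ is stably isomorphic to the orbit relation of a free pmp action of $\Lambda$.
\item $\cR$ \emph{measure embeds} into a locally compact second countable (lcsc) group $H$ if some extension of $\cR$, restricted to some non-null set, has a proper cocycle with values in $H$.
\end{enumerate}
\end{definition}

The terminology is recalled in Section \ref{sec:prelim}. The second notion is very generous. It is implied by the first. It covers the examples of Popa and Vaes, all cross section relations of free actions of lcsc groups \cite{KPV15}, and all subrelations of these. The Feldman--Moore problem thus takes the following form.

\begin{problem}
Is every ergodic pmp equivalence relation measure equivalent to a group? Does it at least measure embed into one?
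\end{problem}

The second question is the counterpart, for equivalence relations, of a question of Chifan, Drimbe and Ioana \cite[Remark 1.1]{CDI23}: does every separable II$_1$ factor embed into a group von Neumann algebra? Ma \cite{Ma26} recently showed that ultraproducts do not, but the separable case is open. In both settings, the difficulty is that the target group is not fixed in advance. It ranges over a continuum and may be tailored to the given object, which defeats separability arguments such as those of \cite{Pop86,Oza04}.

The purpose of this paper is to answer both questions of the Problem in the negative.

\subsection{Absence of measure embeddings into groups}

\begin{main}\label{A}
There exists an ergodic pmp equivalence relation $\cR$ that does not measure embed into any lcsc group.

In particular, $\cR$ is not measure equivalent to any countable group. More generally, no restriction of an extension of $\cR$ to a non-null set is isomorphic to a subrelation of the orbit relation of a free action of a countable group, or of a cross section relation of a free action of an lcsc group.
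\end{main}

To our knowledge, no example was known even for the weakest of these conclusions.

\begin{remark}
\begin{enumerate}
\item The property in Theorem \ref{A} passes to every pmp equivalence relation containing $\cR$. So every pmp equivalence relation on a non-atomic standard space is contained in one with this property.
\item The relation $\cR$ is generated by finitely many transformations, hence by a graphing of bounded degree. No integrability is assumed of the cocycles in Definition \ref{def:me}.
\item Theorem \ref{A} does not answer the question of \cite{CDI23}. For von Neumann algebras it only rules out embeddings that respect Cartan subalgebras, see Corollary \ref{D}.
\end{enumerate}
\end{remark}

\subsection{Rigidity for cocycles}
We deduce Theorem \ref{A} from a statement about all cocycles, proper or not. A cocycle with values in $H$ is \emph{compact} if it admits an equivariant family of probability measures on $H$. For ergodic relations, this means that it is cohomologous to a cocycle with values in a compact subgroup (see \cite[Section 5.2]{Zim84}).

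\begin{main}\label{B}
Let $\Gamma=\SL_3(\mathbb Z)\curvearrowright(X,\mu)$ be a free mixing pmp action with orbit relation $\cR_1$. Let $\cR_0\subset\cR_1$ be the orbit relation of the elementary matrix $u=1+E_{12}$. Then there exists $t\in\operatorname{Aut}(X,\mu)$ normalizing $\cR_0$ such that, with $\cR_2=t\cR_1t^{-1}$, the relation $\cR=\cR_1\vee\cR_2$ has the following property.

For every extension $\cS$ of $\cR$, every lcsc group $H$ and every cocycle $c:\cS\to H$, the restrictions of $c$ to the lifts of $\cR_1$ and $\cR_2$ are compact.
\end{main}

Each of $\cR_1$ and $\cR_2$ comes from a free action, and so has a tautological cocycle into $\Gamma$ that is injective on classes. After they are glued along $\cR_0$, no group detects either of them, on any extension.

\subsection{Applications}
If the hyperfinite subrelation stays ergodic in the extension, then Theorem \ref{B} controls the cocycle on the whole relation.

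\begin{mcor}\label{C}
Let $\cR$ be as in Theorem \ref{B}, and let $\cS$ be an extension in which the lift of $\cR_0$ is ergodic. Then every cocycle of $\cS$ with values in a torsion-free countable group is a coboundary.
\end{mcor}

The next consequence is stated in the language of \cite{CDI23}. We write $\mathcal N_M(A)$ for the group of unitaries of $M$ that normalize $A$.

\begin{mcor}\label{D}
There exists a separable II$_1$ factor $M$ with a Cartan subalgebra $A$ such that the following holds. Let $\Lambda\curvearrowright Z$ be any free pmp action of any countable group, and put $B=\mathrm L^\infty(Z)$ and $P=B\rtimes\Lambda$. Then no unital normal embedding $\theta:M\to P$ satisfies $\theta(A)\subset B$ and $\theta(\mathcal N_M(A))\subset\mathcal N_P(B)$.
\end{mcor}

\subsection{Uniform connectivity under property (T)}
Our construction follows the key idea of \cite{FIT26}. There, two property (T) factors are amalgamated over a hyperfinite subfactor. Property (T) reduces the embeddings of each factor into a fixed target to a countable list. The position of the hyperfinite subfactor is then chosen recursively, in the manner of Popa \cite{Pop81}, so as to defeat every item on the list.

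Here there is no fixed target and no countable list of cocycles. We replace separability by a compactness statement in which the target group does not appear.

\begin{main}\label{E}
Let $\Gamma$ be a countable group with property (T), and let $S\ni e$ be a finite symmetric generating set. Let $\Gamma\curvearrowright(X,\mu)$ be a free pmp action with orbit relation $\cR_1$. For every $\eps>0$ there is $\delta(\eps)\in(0,\eps]$ such that, for every $g\in[\cR_1]$, there is $r=r(\eps,g)\in\mathbb N$ with the following property.

Let $(Y,\nu)$ be any extension and let $Y_0\subset Y$ satisfy $\nu(Y_0)\geq1-\delta(\eps)$. Then for all $y$ outside a set of measure less than $\eps$, there is a path $y=y_0,y_1,\dots,y_k=gy$ in $Y_0$ with $k\leq r$ and $y_{i+1}\in Sy_i$ for all $i$.
\end{main}

The connectivity part of this statement goes back to Lyons and Schramm \cite{LS99} and to Ioana, Kechris and Tsankov \cite{IKT09}. The point for us is the uniformity: $\delta$ does not depend on $g$, and $r$ depends neither on the extension nor on $Y_0$.

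\subsection{Comments on the proof of Theorem \ref{B}}
By Dye's theorem, we may view $\cR_0$ as tail equivalence on a space of sequences of digits. The gluing map $t$ permutes the values of consecutive finite blocks of digits. Let $a\in[\cR_1]$ rotate the first digit of a block, and put $b=tat^{-1}\in[\cR_2]$. Given a cocycle $c$, choose a compact set $K$ that contains its values on the generators of both actions with high probability. By Theorem \ref{E}, the values of $c$ on $a$ and $b$ then lie in $K^r$ with high probability. Crucially, $r$ is known \emph{before} we choose the length of the block and the way $t$ acts on it.

We choose $t$ so that, on most of the space, $a$ and $b$ generate a very large finite graph, which consists of a fixed expander and a random permutation. The cocycle maps this graph to $H$, and the map is Lipschitz on most edges. Since $H$ is homogeneous, an expander on $d$ vertices has only exponentially many such maps, up to translation and bounded error. There are $d!$ permutations, and a first moment estimate shows that for almost all of them, every such map sends most vertices into a set of bounded diameter (Theorem \ref{concentration}). The exceptional permutations depend on $H$. This is why we use all permutations at once, on different parts of the space.

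It follows that $c$ is bounded on long stretches of the orbits of $u$. Bounded generation spreads this bound over a large ball of $\Gamma$, and the spectral gap of $\Gamma$ converts it into compactness. The only feature of $H$ that enters is an integer bounding the growth of the sets $K^j$. So countably many blocks suffice for all groups and all cocycles.

Several ingredients have antecedents. The fact that a Cayley graph has few finite subgraphs is used in the theory of twin-width \cite{BGKTW22,BGTT22}. Theorem \ref{concentration} is a robust relative of the metric Poincar\'e inequalities for random graphs studied in \cite{MN15,ADTT25}. The use of many graphs at each scale is motivated by Osajda's theorem \cite{Osa20}, by which a single suitable sequence of graphs can be embedded into a finitely generated group. Isolating one block of $t$ by a commutator is a device of Neumann and Neumann \cite{NN59}, and the interplay of bounded generation with property (T) was pioneered by Shalom \cite{Sha99}.

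\subsection*{Organization of the paper}
Section \ref{sec:prelim} contains preliminaries, including a criterion for a cocycle to be compact. Theorem \ref{E} is proved in Section \ref{sec:connect}, and the counting argument is given in Section \ref{sec:count}. In Section \ref{sec:rigid} we construct $t$ and prove Theorem \ref{B}. Theorem \ref{A} and Corollaries \ref{C} and \ref{D} are derived in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Equivalence relations and extensions}
Probability spaces are standard, equivalence relations are Borel with countable classes, and null sets are neglected. The full group of a pmp equivalence relation $\cR$ on $(X,\mu)$ is denoted by $[\cR]$.

An \emph{extension} of $\cR$ is a pmp equivalence relation $\cS$ on a space $(Y,\nu)$, together with a measure preserving map $p:Y\to X$ that sends the $\cS$-class of almost every $y$ bijectively onto the $\cR$-class of $p(y)$; see \cite{BHI18}. The \emph{lift} of a subrelation $\cR'\subset\cR$ is
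$$\{(y,y')\in\cS\mid (p(y),p(y'))\in\cR'\}.$$
It is an extension of $\cR'$. Every $g\in[\cR]$ lifts to a unique element of $[\cS]$, which we also denote by $g$, and lifting is a homomorphism. If $\cR$ comes from a free action of $\Gamma$, then its extensions are the pmp actions of $\Gamma$ equipped with a factor map onto $X$.

If $\cR$ is ergodic and $Y'\subset Y$ is non-null and $\cS$-invariant, then $\cS_{|Y'}$ with the normalized measure is again an extension of $\cR$. We will often use that, for a pmp relation with finite classes, the measure of a set is the average of its proportion in the classes.

\subsection{Cocycles}
Let $H$ be an lcsc group. A \emph{cocycle} is a measurable map $c:\cS\to H$ with $c(y'',y')c(y',y)=c(y'',y)$. For $g\in[\cS]$ we write $c(g,y)=c(gy,y)$. We say that $c$ is
\begin{itemize}
\item \emph{proper} if, for almost every $y$ and every compact $K\subset H$, only finitely many $y'$ in the class of $y$ satisfy $c(y',y)\in K$;
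\item \emph{compact} if there is a measurable map $y\mapsto\beta_y\in\Prob(H)$ with $\beta_{y'}=c(y',y)\beta_y$ for $(y',y)\in\cS$;
\item a \emph{coboundary} if $c(y',y)=\phi(y')\phi(y)^{-1}$ for some measurable $\phi:Y\to H$.
\end{itemize}

\begin{lemma}\label{bounded}
Let $c:\cS\to H$ be compact and let $\eps>0$. Then there are $Y'\subset Y$ with $\nu(Y')\geq1-\eps$ and a compact set $K\subset H$ such that $c(\cS_{|Y'})\subset K$.
\end{lemma}

\begin{proof}
Choose a compact set $K_0$ such that $Y'=\{y\mid\beta_y(K_0)>\frac12\}$ has measure at least $1-\eps$. If $y,y'\in Y'$ are equivalent, then $c(y',y)K_0$ meets $K_0$. So we can take $K=K_0K_0^{-1}$.
\end{proof}

\subsection{Word metrics on locally compact groups}
Let $\vol$ be a left Haar measure on $H$, and let $K$ be a compact symmetric neighborhood of $e$. We say that $K$ has \emph{growth at most $N\in\mathbb N$} if
$$\vol(K^j)\leq N^j\vol(K)\quad\text{for all }j\geq1.$$
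Such an $N$ always exists, since $K^2\subset FK$ for some finite set $F$, and then $K^j\subset F^{j-1}K$. Put $K^0=\{e\}$ and
$$\mathrm d_K(h,h')=\inf\{j\geq 0\mid h'h^{-1}\in K^j\}.$$
This is a right invariant metric on $H$ that may take the value $\infty$.

\begin{lemma}\label{net}
Assume that $K$ has growth at most $N$. Then there are a set $\mathcal N\subset H$ and a map $\Pi:H\to\mathcal N$ such that $\Pi(e)=e$, $\mathrm d_K(h,\Pi(h))\leq2$ for all $h\in H$, and every ball of radius $j$ contains at most $N^{j+1}$ points of $\mathcal N$.
\end{lemma}

\begin{proof}
Let $\mathcal N\ni e$ be maximal such that the sets $Kh$, $h\in\mathcal N$, are pairwise disjoint. By maximality, every point of $H$ is within distance $2$ of $\mathcal N$, which gives $\Pi$. If $h\in K^jh_0$, then $Kh\subset K^{j+1}h_0$. The bound follows by using the right Haar measure $E\mapsto\vol(E^{-1})$, which agrees with $\vol$ on the symmetric sets $K$ and $K^{j+1}$.
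\end{proof}

\subsection{Property (T) and bounded generation}\label{sub:T}
Let $\Gamma$ have property (T), and let $S\ni e$ be a finite symmetric generating set. Then there is $\varrho\in(0,1)$ with the following property (see \cite{BHV08}). If $\pi$ is a unitary representation of $\Gamma$, $P$ is the projection onto its invariant vectors and $T=\frac1{|S|}\sum_{s\in S}\pi(s)$, then $\|T-P\|\leq\varrho$. Consequently,
\begin{equation}\label{gap}
\|T^L-P\|\leq\varrho^L\qquad\text{and}\qquad\|\xi-P\xi\|\leq\frac1{1-\varrho}\max_{s\in S}\|\pi(s)\xi-\xi\|
\end{equation}
for every $L\geq 1$ and every vector $\xi$.

The group $\SL_3(\mathbb Z)$ has property (T). For this group we choose $S$ to contain all signed permutation matrices of determinant $1$. Carter and Keller \cite{CK83} proved that there is $J\in\mathbb N$ such that every element of $\SL_3(\mathbb Z)$ is a product of $J$ elementary matrices $1+kE_{ij}$, with $k\in\mathbb Z$ and $i\neq j$. Each of these is conjugate to a power of $u$ by a signed permutation matrix of determinant $1$. Hence every $\gamma\in\SL_3(\mathbb Z)$ can be written as
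\begin{equation}\label{BG}
\gamma=s_0u^{k_1}s_1u^{k_2}\cdots u^{k_J}s_J,\qquad s_i\in S,\ k_i\in\mathbb Z.
\end{equation}

The next lemma allows us to test compactness of a cocycle on a finite subset of $\Gamma$. That subset depends on the target only through its growth.

\begin{lemma}\label{criterion}
Let $\Gamma,S,\varrho$ be as above, let $\Gamma\curvearrowright(Y,\nu)$ be a free pmp action, and let $c$ be a cocycle of its orbit relation with values in $H$. Let $K\subset H$ have growth at most $N$. Assume that $R,L\in\mathbb N$ and $\theta,\eps>0$ satisfy $\varrho^LN^{R+1}\leq\eps$ and
$$\nu(\{y\mid c(\gamma,y)\notin K^R\})\leq\theta\quad\text{for all }\gamma\in S^L.$$
Then $c$ is compact on a $\Gamma$-invariant set of measure at least $1-\theta-\eps$.
\end{lemma}

\begin{proof}
The action $\gamma(y,h)=(\gamma y,c(\gamma,y)h)$ preserves $\nu\times\vol$. Let $\pi$ be its Koopman representation, and put $\xi=1_{Y\times K}$ and $\zeta=1_{Y\times K^{R+1}}$. By assumption, $\langle\pi(\gamma)\xi,\zeta\rangle\geq(1-\theta)\vol(K)$ for all $\gamma\in S^L$. Since $\|\xi\|\|\zeta\|\leq N^{R+1}\vol(K)$, it follows from \eqref{gap} that $f=P\xi$ satisfies
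$$\langle f,\zeta\rangle\geq\langle T^L\xi,\zeta\rangle-\varrho^L\|\xi\|\|\zeta\|\geq(1-\theta-\eps)\vol(K).$$
Each function $T^j\xi$ is nonnegative and has integral $\vol(K)$ over almost every fiber $\{y\}\times H$. A subsequence converges to $f$ almost everywhere. By Fatou's lemma, $f\geq0$ and
$$I(y):=\int_Hf(y,h)\,\mathrm d\!\vol(h)\leq\vol(K)\quad\text{for almost every } y.$$
So the invariant set $Y'=\{y\mid I(y)>0\}$ has measure at least $1-\theta-\eps$. Since $f$ is invariant, the probability measures $\beta_y=I(y)^{-1}f(y,\cdot)\vol$, $y\in Y'$, are equivariant.
\end{proof}

If a cocycle is compact on invariant sets of measure arbitrarily close to $1$, then it is compact. Indeed, one patches the equivariant families along a countable invariant partition.

\subsection{Expanders}\label{sub:exp}
There is $\kappa\in(0,1)$ such that every finite set $W$, say of size $d$, has two permutations $\alpha_0,\alpha_1$ with the following property. For every $U\subset W$ with $|U|\leq d/2$, there are at least $\kappa|U|$ pairs $(w,i)\in W\times\{0,1\}$ for which exactly one of $w$ and $\alpha_iw$ lies in $U$. For large $d$, two random permutations have this property (see \cite{HLW06}). For the finitely many other $d$, take a cycle and decrease $\kappa$. We fix $\kappa$, and we fix such a pair for every $W$.

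\begin{lemma}\label{partition}
Assume that a partition of $W$ separates $w$ from $\alpha_iw$ for at most $k$ pairs $(w,i)$, where $2k/\kappa<d$. Then one of its parts omits at most $2k/\kappa$ points of $W$.
\end{lemma}

\begin{proof}
Sum the expansion inequality over the parts of size at most $d/2$. Each separated pair is counted at most twice, so these parts have at most $2k/\kappa<d$ elements in total. The remaining points form a single part.
\end{proof}

\section{Uniform connectivity}\label{sec:connect}

In this section we prove Theorem \ref{E}. We first find paths of some finite length, as in \cite{LS99,IKT09}. We then bound their length by compactness.

\begin{proof}[\bf Proof of Theorem \ref{E}]
Let $\varrho$ be as in Subsection \ref{sub:T} and put $\delta=\eps(1-\varrho)^2/34$. Fix $g\in[\cR_1]$. By a \emph{path} we mean a finite sequence with $y_{i+1}\in Sy_i$ for all $i$.

\begin{claim}\label{connected}
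Let $(Y,\nu)$ be an extension and let $\nu(Y_0)\geq1-\delta$. Then the set of $y$ that are not joined to $gy$ by a path in $Y_0$ has measure less than $\eps$.
\end{claim}

\begin{proof}[Proof of Claim \ref{connected}]
Declare two points $\mathcal T$-equivalent if they are equal or are joined by a path in $Y_0$. Let $\mathcal H_y$ be the $\ell^2$-space of the set of $\mathcal T$-classes contained in $\Gamma y$. This space depends only on the orbit of $y$. So $\Gamma$ acts unitarily on $\int^\oplus_Y\mathcal H_y\,\mathrm d\nu(y)$ by $(\pi(\gamma)\eta)(y)=\eta(\gamma^{-1}y)$.

Let $\xi(y)\in\mathcal H_y$ be the unit basis vector given by the $\mathcal T$-class of $y$. For $s\in S$ we have
$$\|\pi(s)\xi-\xi\|^2=2\nu(\{y\mid(y,sy)\notin\mathcal T\})\leq4\delta.$$
By \eqref{gap}, $\|\xi-P\xi\|^2\leq4\delta/(1-\varrho)^2$. Hence the complement of the set
$$Y_1=\{y\mid\|\xi(y)-(P\xi)(y)\|<\tfrac12\}$$
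has measure at most $16\delta/(1-\varrho)^2$. The section $P\xi$ is constant along orbits, and distinct basis vectors are at distance $\sqrt2$. So two points of $Y_1$ in the same orbit are $\mathcal T$-equivalent. Thus $y$ is joined to $gy$ in $Y_0$ as soon as $y\in Y_0\cap Y_1$ and $gy\in Y_1$. This fails on a set of measure at most $\delta+32\delta/(1-\varrho)^2<\eps$.
\end{proof}

Let $Z=\{0,1\}^\Gamma$, with the action $(\gamma z)(h)=z(h\gamma)$, and let $Z_0=\{z\mid z(e)=1\}$. Let $\mathcal P$ be the set of $\Gamma$-invariant probability measures $\lambda$ on $X\times Z$ that have first marginal $\mu$ and satisfy $\lambda(X\times Z_0)\geq1-\delta$. Give $\mathcal P$ the weakest topology for which $\lambda\mapsto\lambda(E\times O)$ is continuous for every Borel set $E\subset X$ and every clopen set $O\subset Z$.

The space $\mathcal P$ is compact. Indeed, disintegration identifies the measures with first marginal $\mu$ with the unital positive maps $C(Z)\to\mathrm L^\infty(X)$. These form a compact set for pointwise weak$^*$ convergence, and the other two conditions are closed.

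For $\gamma\in\Gamma$, put $E_\gamma=\{x\mid gx=\gamma x\}$. Let $O_{\gamma,r}$ be the set of $z\in Z$ for which there are $e=h_0,h_1,\dots,h_k=\gamma$ with $k\leq r$, $h_{i+1}\in Sh_i$ and $z(h_i)=1$ for all $i$. This set is clopen, and it is empty unless $\gamma\in S^r$. Therefore
$$F_r(\lambda)=\sum_{\gamma\in\Gamma}\lambda(E_\gamma\times O_{\gamma,r})$$
is an increasing sequence of continuous functions on $\mathcal P$. The action on $X$ is free, so $F_r(\lambda)$ is the measure of the set of points $y\in X\times Z$ that are joined to $gy$ by a path of length at most $r$ in $X\times Z_0$. By Claim \ref{connected}, the increasing open sets $\{F_r>1-\eps\}$ cover $\mathcal P$. By compactness, there is $r$ with $F_r>1-\eps$ on all of $\mathcal P$.

Finally, let $p:(Y,\nu)\to(X,\mu)$ be any extension and let $\nu(Y_0)\geq1-\delta$. Put $z_y(h)=1_{Y_0}(hy)$. The map $y\mapsto(p(y),z_y)$ is equivariant and pushes $\nu$ to some $\lambda\in\mathcal P$. The inequality $F_r(\lambda)>1-\eps$ is the desired conclusion.
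\end{proof}

\section{A counting argument}\label{sec:count}

We now show that a map from an expander to a group must concentrate if it is also nearly Lipschitz for a random permutation. The bound does not depend on the size of the expander, and it depends on the group only through its growth. Put $C=100/\kappa^2$.

\begin{theorem}\label{concentration}
For every $\eps>0$ and $N,r\in\mathbb N$ there is $R=R(\eps,N,r)\in\mathbb N$ with the following property. Let $W$ be a set of size $d$, with the permutations $\alpha_0,\alpha_1$ from Subsection \ref{sub:exp}. Let $H$ be an lcsc group and let $K\subset H$ have growth at most $N$. Then there is $\Sigma\subset\Sym(W)$ with $|\Sigma|\leq2^{-d}d!$ such that the following holds for every $\alpha_2\in\Sym(W)\setminus\Sigma$.

Suppose that $\phi:W\to H$ satisfies
\begin{equation}\label{lip}
\mathrm d_K(\phi(w),\phi(\alpha_iw))\leq r\quad\text{for }i=0,1,2,
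\end{equation}
for all but at most $\eps d$ points $w\in W$. Then there is $W_*\subset W$ such that $|W\setminus W_*|\leq C\eps d$ and $\phi(W_*)$ has $\mathrm d_K$-diameter at most $R$.
\end{theorem}

\begin{proof}
We may assume that $C\eps<1$, since otherwise we can take $W_*=\emptyset$. Let $\mathcal N$ and $\Pi$ be given by Lemma \ref{net}. Put
$$q=r+4,\qquad D=N^{q+1},\qquad\eta=\tfrac12(8D)^{-1/\eps},\qquad R=\lceil4q/\eta\rceil+4.$$

Let $B\subset W$ with $|B|\leq\eps d$. Consider the graph on $W$ with edges $\{w,\alpha_iw\}$, for $w\notin B$ and $i\in\{0,1\}$. Its components separate at most $2\eps d$ pairs $(w,i)$. By Lemma \ref{partition}, it has a component $W_B$ with
\begin{equation}\label{giant}
|W\setminus W_B|\leq4\eps d/\kappa.
\end{equation}
For each $B$, fix a point $w_B\in W_B$.

Call $(B,\psi)$ \emph{admissible} if $\psi:W_B\to\mathcal N$ satisfies $\psi(w_B)=e$, and $\mathrm d_K(\psi(w),\psi(w'))\leq q$ for every edge $\{w,w'\}$ of $W_B$. There are at most $2^d$ choices for $B$. Once $B$ is fixed, we reveal $\psi$ along a spanning tree of $W_B$, with at most $D$ choices at each vertex. So there are at most $(2D)^d$ admissible pairs.

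For an admissible pair and $w\in W_B$, put
$$V(w)=\{w'\in W_B\mid\mathrm d_K(\psi(w),\psi(w'))\leq q\}.$$
Call $w$ \emph{light} if $|V(w)|\leq\eta d$. Let $\Sigma$ be the set of $\alpha\in\Sym(W)$ for which there is an admissible pair with at least $\eps d$ light points $w$ satisfying $\alpha w\in V(w)$.

\begin{claim}\label{small}
$|\Sigma|\leq2^{-d}d!$.
\end{claim}

\begin{proof}[Proof of Claim \ref{small}]
Put $k=\lceil\eps d\rceil$, so that $k-1<d/2$. Fix an admissible pair and $k$ of its light points. The proportion of permutations that send each of these points $w$ into $V(w)$ is at most
$$\frac{(\eta d)^k}{d(d-1)\cdots(d-k+1)}\leq(2\eta)^k\leq(2\eta)^{\eps d}=(8D)^{-d}.$$
There are at most $2^d$ choices for the $k$ points. Hence $|\Sigma|/d!\leq(2D)^d\,2^d\,(8D)^{-d}=2^{-d}$.
\end{proof}

Now let $\alpha_2\notin\Sigma$ and let $\phi$ be as in the statement. Let $B$ be the set of points where \eqref{lip} fails. Since $\mathrm d_K$ is right invariant, we may translate $\phi$ and assume that $\phi(w_B)=e$. Put $\psi=\Pi\circ\phi_{|W_B}$. Then $(B,\psi)$ is admissible.

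If $w\in W_B\setminus B$, then either $\alpha_2w\notin W_B$ or $\alpha_2w\in V(w)$. By \eqref{giant} and the definition of $\Sigma$, the set $W_B\setminus B$ contains at most $(4/\kappa+1)\eps d$ light points. Let $W'$ be the set of points of $W_B\setminus B$ that are not light. Then
$$|W\setminus W'|\leq(8/\kappa+2)\eps d\leq10\eps d/\kappa.$$

Define a second graph, on $W'$, by joining $w$ and $w'$ when $\mathrm d_K(\psi(w),\psi(w'))\leq2q$. Partition $W$ into the components of this graph and the singletons outside $W'$. For $i\in\{0,1\}$, the points $w$ and $\alpha_iw$ are not separated if both lie in $W'$. So at most $4|W\setminus W'|\leq40\eps d/\kappa$ pairs are separated. By Lemma \ref{partition}, some part $W_*$ satisfies $|W\setminus W_*|\leq80\eps d/\kappa^2\leq C\eps d$.

It remains to bound the diameter, and we may assume that $W_*$ is a component of the second graph. Let $w_0,\dots,w_k$ be a shortest path between two of its points. The sets $V(w_0),V(w_2),V(w_4),\dots$ are pairwise disjoint, because a common point would give a shortcut. Each of them has more than $\eta d$ elements, so $k<2/\eta$. Thus $\psi(W_*)$ has diameter at most $4q/\eta$, and $\phi(W_*)$ has diameter at most $R$.
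\end{proof}

\section{Rigidity of cocycles}\label{sec:rigid}

This section contains the proof of Theorem \ref{B}. Let $\Gamma=\SL_3(\mathbb Z)$, and let $S$, $\varrho$ and $J$ be as in Subsection \ref{sub:T}. The action is free and mixing, so $u$ acts freely and ergodically. By Dye's theorem \cite{Dye59}, we may identify $(X,\mu)$ with $(\mathbb Z/4\mathbb Z)^{\mathbb N}$, equipped with its Haar measure, in such a way that $\cR_0$ is tail equivalence. We call the coordinates \emph{digits}. Let $G_m<[\cR_0]$ be the finite group of translations of the first $m$ digits.

\subsection{Construction of the gluing map}
Let $(\eps_n,N_n)_{n\geq1}$ enumerate all pairs $(1/j,N)$ with $j,N\in\mathbb N$. We define recursively integers $1=m_1<m_2<\cdots$, and permutations $t_n$ of the values of the digits in $[m_n,m_{n+1})$.

Suppose that $m=m_n$ is defined, and write $(\eps,N)=(\eps_n,N_n)$. We make the following choices, in this order.
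\begin{enumerate}
\item[(i)] Let $r=\max_{g\in G_m}r(\eps^2,g)$, as given by Theorem \ref{E}.
\item[(ii)] Let $R=R(\eps,N,4r)$, as given by Theorem \ref{concentration}. Put $R_1=2R+2r$ and $R_2=JR_1+J+1$.
\item[(iii)] Choose $L\in\mathbb N$ with $\varrho^LN^{R_2+1}\leq\eps$. Fix a factorization \eqref{BG} of each $\gamma\in S^L$, and let $\mathcal E\subset\mathbb Z$ be the finite set of exponents that occur.
\item[(iv)] Choose $\ell\in\mathbb N$ so large that $d=4^\ell$ satisfies $2^{1-d}\leq\eps$, and that
\begin{equation}\label{long}
\mu(\{x\mid(u^kx)_i=x_i\text{ for all }i>m+\ell\})\geq1-\eps\quad\text{for all }k\in\mathcal E.
\end{equation}
This is possible because $\mathcal E$ is finite and $u^k\in[\cR_0]$. Let $W=(\mathbb Z/4\mathbb Z)^\ell$, with its expanding pair $\alpha_0,\alpha_1$.
\item[(v)] Choose $\ell'\in\mathbb N$ with $4^{\ell'}\geq d!$, and let $\Omega=(\mathbb Z/4\mathbb Z)^{\ell'}$. Choose a map $\Omega\ni\omega\mapsto\alpha_2^\omega\in\Sym(W)$ that takes each value at most $2|\Omega|/d!$ times.
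\end{enumerate}
Put $m_{n+1}=m+\ell+\ell'+1$. We write the digits in $[m_n,m_{n+1})$ as $(j,w,\omega)\in\mathbb Z/4\mathbb Z\times W\times\Omega$, and define
$$t_n(j,w,\omega)=(j,\sigma_j^\omega w,\omega),$$
where
$$\sigma^\omega_0=1,\qquad\sigma^\omega_1=\alpha_0,\qquad\sigma_2^\omega=\alpha_1\alpha_0,\qquad\sigma_3^\omega=\alpha_2^\omega\alpha_1\alpha_0.$$

Let $t=\prod_nt_n$, where each $t_n$ acts on its own block of digits. Then $t$ preserves $\mu$ and normalizes $\cR_0$. Put $\cR_2=t\cR_1t^{-1}$ and $\cR=\cR_1\vee\cR_2$. Note that $\cR_0\subset\cR_1\cap\cR_2$.

We record the effect of one block. Let $a\in G_m$ add $1$ to the digit $m=m_n$, and let $b=tat^{-1}\in[\cR_2]$. The maps $t_{n'}$ with $n'\neq n$ commute with $a$ and $t_n$, so $b=t_nat_n^{-1}$. Therefore
$$b(i,w,\omega)=(i+1,\alpha_iw,\omega)\quad\text{for }i=0,1,2,$$
where $\alpha_2$ stands for $\alpha_2^\omega$. For $i=0,1,2$, let $g_i\in[\cR_0]$ apply $\alpha_i$ to the coordinate $w$ and fix all other digits. Then
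\begin{equation}\label{words}
g_i=a^{3-k}ba^k\quad\text{on the set }\{x\mid x_m=i-k\},\qquad k=0,1,2,3.
\end{equation}

\subsection{Proof of Theorem \ref{B}}
Let $\cS$ be an extension of $\cR$ on $(Y,\nu)$, with factor map $p$. Let $\cS_i$ be the lift of $\cR_i$, and let $c:\cS\to H$ be a cocycle into an lcsc group. By the digits of $y\in Y$ we mean those of $p(y)$.

Fix $\eps=1/j$, where $j\in\mathbb N$. Since $H$ is $\sigma$-compact, there is a compact symmetric neighborhood $K$ of $e$ such that
$$Y_0=\{y\mid c(s,y)\in K\text{ and }c(tst^{-1},y)\in K\text{ for all }s\in S\}$$
has measure at least $1-\delta(\eps^2)$. Let $N$ be such that $K$ has growth at most $N$, and choose $n$ with $(\eps_n,N_n)=(\eps,N)$. From now on we use the notation of stage $n$ of the construction. For $(y',y)\in\cS$, put
$$\dist(y,y')=\mathrm d_K(e,c(y',y)).$$
By the cocycle identity, this is a pseudometric on each class, possibly with infinite values.

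\begin{claim}\label{cheap}
For every $g\in G_m\cup\{b\}$ we have $\nu(\{y\mid\dist(y,gy)>r\})\leq\eps^2$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cheap}]
For $g\in G_m$, apply Theorem \ref{E} to $Y_0$. Each step of a path in $Y_0$ has length at most $1$ for $\dist$.

For $b$, let $\gamma\in\Gamma$ act on $Y$ by the lift of $t\gamma t^{-1}$. With the factor map $t^{-1}p$, this is another extension of $\Gamma\curvearrowright X$. The lift of $a$ to this extension is the lift of $b$ to $\cS$. Now apply Theorem \ref{E} to this extension, to $a$ and to $Y_0$.
\end{proof}

We single out three finite subrelations of $\cS_0$. Two equivalent points lie in the same \emph{column} if they differ only in the first $m$ digits. They lie in the same \emph{row} if they differ only in the coordinate $w$, and in the same \emph{grid} if they differ only in the first $m+\ell$ digits. Since $p$ is class-bijective, each grid is a copy of $G_m\times W$, and each of its rows meets each of its columns in exactly one point.

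\begin{claim}\label{rows}
There is $Y_1\subset Y$ with $\nu(Y\setminus Y_1)\leq(C+49)\eps$ such that $\dist(y,y')\leq R$ for all $y,y'\in Y_1$ in the same row.
\end{claim}

\begin{proof}[Proof of Claim \ref{rows}]
Call $y$ \emph{bad} if $\dist(y,g_iy)>4r$ for some $i\in\{0,1,2\}$. In \eqref{words} there are $3\cdot4$ words, each with $4$ letters. By Claim \ref{cheap}, the bad points form a set of measure at most $48\eps^2$. So the rows with more than $\eps d$ bad points cover a set of measure at most $48\eps$.

Let $\Sigma$ be given by Theorem \ref{concentration} for $W$, $H$, $K$ and the parameters $(\eps,N,4r)$. The coordinate $\omega$ is constant on each row, and it is uniformly distributed because $p$ preserves the measure. By (iv) and (v), the rows with $\alpha_2^\omega\in\Sigma$ cover a set of measure at most $2\cdot2^{-d}\leq\eps$.

Consider any other row, and enumerate it as $(y_w)_{w\in W}$ according to the coordinate $w$. Then $g_iy_w=y_{\alpha_iw}$. Define $\phi(w)=c(y_w,y_0)$, where $0$ is the zero element of $W$. We have
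$$\mathrm d_K(\phi(w),\phi(w'))=\dist(y_w,y_{w'})\quad\text{for all }w,w'\in W.$$
Hence Theorem \ref{concentration} applies. It gives a subset of the row that has diameter at most $R$ and omits at most $C\eps d$ points. There are finitely many subsets of $W$, so this subset can be chosen measurably. Let $Y_1$ be the union of the chosen subsets.
\end{proof}

Put $C_1=2(C+51)$.

\begin{claim}\label{grids}
There is $Y_3\subset Y$ with $\nu(Y\setminus Y_3)\leq C_1\eps$ such that $\dist(y,y')\leq R_1$ for all $y,y'\in Y_3$ in the same grid.
\end{claim}

\begin{proof}[Proof of Claim \ref{grids}]
Let $Y_2$ be the set of points that are within distance $r$ of more than half of the points in their column. Averaging Claim \ref{cheap} over $G_m$ gives $\nu(Y\setminus Y_2)\leq2\eps^2\leq2\eps$. Any two points of $Y_2$ in the same column are at distance at most $2r$.

Let $Y_3$ be the set of $y\in Y_1\cap Y_2$ such that more than half of the row of $y$ lies in $Y_1\cap Y_2$. Then
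$$\nu(Y\setminus Y_3)\leq2\nu(Y\setminus(Y_1\cap Y_2))\leq C_1\eps.$$
Let $y,y'\in Y_3$ be in the same grid. Some column meets the row of $y$ in a point $z$, and the row of $y'$ in a point $z'$, with $z,z'\in Y_1\cap Y_2$. Therefore
$$\dist(y,y')\leq\dist(y,z)+\dist(z,z')+\dist(z',y')\leq R+2r+R=R_1.\qedhere$$
\end{proof}

We can now show that $c$ is compact on $\cS_1$. By \eqref{long} and Claim \ref{grids},
$$\nu(\{y\mid\dist(y,u^ky)>R_1\})\leq(2C_1+1)\eps\quad\text{for all }k\in\mathcal E.$$
By the choice of $K$, we also have $\nu(\{y\mid\dist(y,sy)>1\})\leq\eps$ for all $s\in S$. Put $C_2=J(2C_1+1)+J+1$, which is an absolute constant. The factorizations fixed in (iii) now give
$$\nu(\{y\mid c(\gamma,y)\notin K^{R_2}\})\leq C_2\eps\quad\text{for all }\gamma\in S^L.$$
Since $\varrho^LN^{R_2+1}\leq\eps$, Lemma \ref{criterion} shows that $c_{|\cS_1}$ is compact on an $\cS_1$-invariant set of measure at least $1-(C_2+1)\eps$. As $\eps=1/j$ was arbitrary, $c_{|\cS_1}$ is compact.

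It remains to treat $\cS_2$. Let $\eps>0$. For every $k\in\mathbb Z$, the transformation $tu^kt^{-1}$ belongs to $[\cR_0]\subset[\cR_1]$. By Lemma \ref{bounded}, there is a compact symmetric neighborhood $K$ of $e$ such that
$$\nu(\{y\mid c(tgt^{-1},y)\notin K\})\leq\eps\quad\text{for all }g\in S\cup\{u^k\mid k\in\mathbb Z\}.$$
By \eqref{BG}, for every $\gamma\in\Gamma$ we have $c(t\gamma t^{-1},y)\in K^{2J+1}$ outside a set of measure at most $(2J+1)\eps$. Apply Lemma \ref{criterion} to the action of $t\Gamma t^{-1}$, with $L$ large enough. It shows that $c_{|\cS_2}$ is compact on an $\cS_2$-invariant set of measure at least $1-(2J+2)\eps$. Hence $c_{|\cS_2}$ is compact, and the proof of Theorem \ref{B} is complete.\hfill$\square$

\section{Proofs of main results}\label{sec:main}

Throughout this section, $\cR$ is given by Theorem \ref{B}. For Theorem \ref{A} and Corollary \ref{D}, we may start from a Bernoulli action of $\SL_3(\mathbb Z)$. The relation $\cR$ is ergodic because it contains $\cR_0$.

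\subsection{Proof of Theorem \ref{A}}
Assume that $\cS$ is an extension of $\cR$ on $(Y,\nu)$, that $E\subset Y$ is non-null, and that $c:\cS_{|E}\to H$ is a proper cocycle into an lcsc group. After replacing $Y$ by the saturation of $E$, we may assume that $E$ meets every class. Choose a measurable map $\rho:Y\to E$ that is the identity on $E$ and satisfies $(\rho(y),y)\in\cS$. Then $(y',y)\mapsto c(\rho(y'),\rho(y))$ extends $c$ to a cocycle on $\cS$.

By Theorem \ref{B} and Lemma \ref{bounded}, there are a non-null set $E'\subset E$ and a compact set $K\subset H$ such that $c(u^k,y)\in K$ whenever $y,u^ky\in E'$. By Poincar\'e recurrence, almost every $y\in E'$ returns to $E'$ infinitely often under $u$. The points $u^ky$ are distinct because $u$ acts freely. This contradicts the properness of $c$.

For the remaining assertions, consider a free action of an lcsc group $H$ and a cross section. If $H$ is countable, we may take the whole space as the cross section. The equation $y'=c(y',y)y$ defines a cocycle on the cross section relation. It is injective on each class. It is also proper, because each orbit meets the cross section in a uniformly discrete set. The restriction of a proper cocycle to a subrelation is proper. So an isomorphism as in the statement would give a measure embedding of $\cR$ into $H$.\hfill$\square$

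\subsection{Proof of Corollary \ref{C}}
Let $c:\cS\to\Lambda$ be a cocycle into a torsion-free countable group, and let $i\in\{1,2\}$. Theorem \ref{B} gives an $\cS_i$-equivariant family $\beta_y^i\in\Prob(\Lambda)$. The atoms of $\beta^i_y$ of maximal mass form a non-empty finite set $F_y^i\subset\Lambda$, and these sets are $\cS_i$-equivariant.

Since $\Lambda$ is torsion-free, it acts freely on the countable collection of its non-empty finite subsets. Fix a representative of each orbit, and let $\phi_i(y)\in\Lambda$ be the unique element that carries the appropriate representative to $F_y^i$. Then
$$c(y',y)=\phi_i(y')\phi_i(y)^{-1}\quad\text{for }(y',y)\in\cS_i.$$
The function $y\mapsto\phi_2(y)^{-1}\phi_1(y)$ is $\cS_0$-invariant, hence constant. So $c(y',y)=\phi_1(y')\phi_1(y)^{-1}$ holds on both $\cS_1$ and $\cS_2$, and therefore on $\cS=\cS_1\vee\cS_2$.\hfill$\square$

\subsection{Proof of Corollary \ref{D}}
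Let $M=\mathrm L(\cR)$ and $A=\mathrm L^\infty(X)$, and denote by $v_g$, $g\in[\cR]$, the canonical unitaries. Assume that $\theta:M\to P$ is an embedding as in the statement. It preserves the trace because $M$ is a II$_1$ factor. So $\theta(f)=f\circ p$ for all $f\in A$, where $p:Z\to X$ is a measure preserving map.

Let $G<[\cR]$ be a countable group that generates $\cR$, and let $\cR_\Lambda$ be the orbit relation of $\Lambda\curvearrowright Z$. For $g\in G$, the unitary $\theta(v_g)$ normalizes $B$. Hence it equals $f_gv_{\tilde g}$ for a unique $f_g\in\mathcal U(B)$ and a unique $\tilde g\in[\cR_\Lambda]$, see \cite{FM77}. The map $g\mapsto\tilde g$ is a homomorphism, and $p\circ\tilde g=g\circ p$.

Let $E$ be the set of fixed points of $g$. Then $v_g1_E=1_E$, so $\tilde g$ is the identity on $p^{-1}(E)$. Thus $p$ is bijective on almost every $G$-orbit in $Z$. In other words, the orbit relation of $G\curvearrowright Z$ is an extension of $\cR$ that is contained in $\cR_\Lambda$. This contradicts Theorem \ref{A}.\hfill$\square$

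\end{document}
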